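# Sharp partial regularity of the free boundary for a semilinear vector-valued minimization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimizers $u:D\subset\mathbb R^n\to\mathbb R^m$ of $\int_D|\nabla u|^2+F(|u|)$, where $F$ is convex, analytic at $0$, and $F'(0)>0$. The case $F(s)=2s$ is the vectorial obstacle problem of Andersson, Shahgholian, Uraltseva and Weiss. The degenerate free boundary $\partial\{|u|>0\}\cap\{\nabla u=0\}$ has so far been described only near its regular points. We prove that it is a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-2$, for all $n$ and $m$ and with no sign condition. The bound is attained. We also show that the whole free boundary is rectifiable and has locally finite $\mathcal H^{n-1}$-measure. The main step is a strong unique continuation theorem at points where two sheets of the free boundary meet, with arbitrary directions of $u$ on the two sides.

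**Keywords:** Free boundary; Elliptic system; Obstacle problem; Singular set; Unique continuation.

## 1. Introduction

This paper concerns minimizers, with prescribed boundary values, of
$$\int_D|\nabla u|^2+F(|u|)\,dx,\qquad u:D\to\mathbb R^m,$$
where $D\subset\mathbb R^n$ is a bounded Lipschitz domain, $n\ge2$ and $m\ge1$. With $f=F'/2$, they are the solutions of
$$\Delta u=f(|u|)\frac u{|u|}\chi_{\{|u|>0\}}.\tag{1.1}$$
The free boundary $\Gamma=D\cap\partial\{|u|>0\}$ splits into $\Gamma_0=\Gamma\cap\{\nabla u=0\}$ and $\Gamma_1=\Gamma\setminus\Gamma_0$. The implicit function theorem places $\Gamma_1$ locally inside $C^1$ hypersurfaces. Our subject is the structure of the whole of $\Gamma_0$.

### 1.1. Background of the problem

Andersson, Shahgholian, Uraltseva and Weiss [1] introduced (1.1) with $f\equiv1$ as the equilibrium of a cooperative reaction-diffusion system. They proved that $\Gamma$ is $C^{1,\beta}$ near regular points, that is, points with a half-space blow-up. Du and Zhou [9] extended this to non-homogeneous $F$ and left the remaining points of $\Gamma_0$ as an open problem. Fotouhi and Koch [14] proved analyticity of the regular part for power nonlinearities. Du, Tang and Wang [8] recently obtained the optimal $C^{1,1}$ bound for $f\equiv1$. These results do not bound the size of the set where $\Gamma_0$ fails to be smooth.

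More is known for the classical scalar obstacle problem. Following Caffarelli [5], Figalli and Serra [12], and Figalli, Ros-Oton and Serra [11], Franceschini and Zatoń [15] showed that, up to a set of dimension $n-2$, the singular set is locally *contained* in a $C^\infty$ hypersurface. This allows it to be an arbitrary closed subset of that hypersurface, which does happen for smooth $x$-dependent right-hand sides (see the examples in [15]). Excluding such behaviour is a unique continuation problem. Sakai [17] solved it in the plane by complex analysis; see [10] for a recent approach, also planar.

For $m=1$, (1.1) is a two-phase membrane problem. When $f$ is constant, its free boundary near a branch point is a union of two $C^1$ graphs [18]. For $m\ge2$ two sheets can meet with any angle between the two directions of $u$. There is no ordering of solutions, and the linearized system has an inverse-square potential along the free boundary.

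### 1.2. Basic assumptions and definitions

As in [9], we assume that $F\in C^{2,\alpha}([0,\infty))$ and
$$F(0)=0,\qquad 0<c_0\le f\le C_0,\qquad 0\le F''\le C_0.\tag{1.2}$$
Unless stated otherwise, we also assume that
$$F\text{ is real analytic at }0.\tag{1.3}$$
Dividing $u$ by $f(0)$, we take $f(0)=1$.

For unit vectors $\nu\in\mathbb R^n$ and $\mathbf e^\pm\in\mathbb R^m$, the maps $h^\pm=\frac12(\pm x\cdot\nu)_+^2\,\mathbf e^\pm$ are *half-space solutions*. We call $h=h^++h^-$ a *double-plane solution*.

**Definition 1.1.** A point of $\Gamma_0$ is *analytic* if it has a neighbourhood in which $\Gamma=\Gamma_0$ is a real analytic hypersurface, and on each side of this hypersurface one of the following holds: $u\equiv0$; or $u$ has no zeros and $u/|u|$ extends continuously, with analytic boundary values. The set of the other points of $\Gamma_0$ is denoted by $\Sigma$. It is closed in $D$.

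### 1.3. Main results and plan of this paper

**Theorem 1.2 (Partial regularity).** *Assume (1.2) and (1.3), and let $u$ solve (1.1). Then*
$$\dim_{\mathcal H}\Sigma\le n-2 .$$

**Theorem 1.3 (Measure).** *Under (1.2) alone, $\Gamma$ has locally finite $\mathcal H^{n-1}$-measure. If (1.3) also holds, then $\Gamma$ is countably $(n-1)$-rectifiable.*

**Corollary 1.4.** *Assume (1.2) and (1.3).*

1. *The non-regular points of $D\cap\partial\,\mathrm{int}\{u=0\}$ form a set of dimension at most $n-2$.*
2. *If the components of $u$ are nonnegative, the entire free boundary is an analytic hypersurface outside a closed set of dimension at most $n-2$.*

**Remark 1.5.** The bound is sharp. For $f\equiv1$, the map $u=\frac13\sqrt{x_1^2+x_2^2}\,(x_1,x_2)$ is a solution with $\Sigma=\{0\}\times\mathbb R^{n-2}$. Double-plane solutions show that two-sided points must be allowed in Definition 1.1. We do not know whether (1.3) can be dropped. For $\Gamma_1$ we prove only Theorem 1.3.

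Section 2 contains comparison estimates. In Section 3 we show that, outside a set of dimension $n-2$, every point of $\Gamma_0$ is regular or of *infinite order*. This parallels [11, 12, 15], but needs no frequency formula for the system.

Sections 4–6 prove that points of infinite order are analytic. We approximate $u$ at each scale by a sum of two exact one-sided solutions, and continue the gap between their free boundaries to complex discs of almost full radius. Up to a superlinear error, the two sides interact through a nonnegative boundary source, whatever the angle between $\mathbf e^+$ and $\mathbf e^-$. This source moves the spherical means of the even Taylor terms of the gap in one direction, which gives a Carleman-type inequality. The use of a sign in this way goes back to the local Hopf lemma of Baouendi and Rothschild [3]; see also Berhanu [4].

The main results are proved in Section 7. Two appendices contain linear estimates and a Cauchy–Kovalevskaya theorem.

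### 1.4. Notations

- $x=(x',x_n)$, $B_r'\subset\mathbb R^{n-1}$ is a ball, and $B_r^+=B_r\cap\{x_n>0\}$.
- $\hat p=p/|p|$, $\hat0=0$, and $N(p)=f(\sigma|p|)\hat p$. From now on a *solution* solves $\Delta u=N(u)$ for some $\sigma\in[0,1]$. The rescaling $r^{-2}u(y+rx)$ replaces $\sigma$ by $\sigma r^2$.
- For $G$ analytic near $0\in\mathbb R^{n-1}$, $G_{(l)}$ is its Taylor term of degree $l$, and $\ell_k(G)$ is the mean of $G_{(k)}$ over $S^{n-2}$. We put
$$[G]_r=\sup\{|G(\zeta\theta)|:\ \theta\in S^{n-2},\ \zeta\in\mathbb C,\ |\zeta|<r\},$$
using holomorphic continuation in $\zeta$. Thus $\sup_{S^{n-2}}|G_{(l)}|\le r^{-l}[G]_r$.
- Many statements lose an arbitrary fraction $\delta$ of the radius. Their constants depend on $n,m,F,\delta$. When several are applied in a row, we use them with a smaller $\delta$ without comment.

Adding a dummy variable if necessary, we assume $n\ge3$ in the proof of Theorem 1.2.

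## 2. Comparison estimates and linearization

In this section we estimate the difference of two solutions. We first recall the following facts from [1] and [9, Sections 2–3].

**Proposition 2.1.** *Solutions belong to $W^{2,p}_{loc}$ for all $p<\infty$, and $\sup_{B_r(y)}|u|\ge r^2/2n$ for $y\in\overline{\{u\ne0\}}$. Locally uniformly in $y\in\Gamma_0$, one has $|u|\le Cr^2$ and $|\nabla u|\le Cr$ in $B_r(y)$. The energy*
$$W(y,r)=r^{-n-2}\int_{B_r(y)}\big(|\nabla u|^2+F(|u|)\big)-2r^{-n-3}\int_{\partial B_r(y)}|u|^2$$
*of a solution of (1.1) satisfies*
$$\partial_rW\ge2r^{-n-4}\int_{\partial B_r(y)}|\psi_y|^2,\qquad \psi_y=(x-y)\cdot\nabla u-2u .$$
*Blow-ups at points of $\Gamma_0$ are nonzero $2$-homogeneous solutions with $\sigma=0$.*

Since $f$ is nondecreasing,
$$(N(p)-N(q))\cdot(p-q)\ge(|p|+|q|)(1-\hat p\cdot\hat q)\ge0.\tag{2.1}$$
In particular, $|u-U|$ is subharmonic for any two solutions $u,U$.

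**Lemma 2.2.** *Let $U^\pm$ be solutions in $B_1$ with $\{U^\pm\neq0\}=\Omega^\pm=\{t^\pm>0\}$, where $t^\pm=\pm x_n-g^\pm(x')$ and the $g^\pm$ are small in $C^1$. Put $\omega^\pm=\hat U^\pm$, and assume that $|U^\pm|\simeq(t^\pm)^2$, $|\nabla U^\pm|\le Ct^\pm$ and $|\nabla\omega^\pm|\le C$ in $\Omega^\pm$. Let $U=U^++U^-$, and let $u$ be a solution with*
$$|u-U|\le\varepsilon,\qquad |g^++g^-|\le\varepsilon .$$
*(We also allow $U^-\equiv0$, without the last condition.) Put $\Theta=1-\hat u\cdot\omega^+$. Then, with all integrals restricted to $B_{1-\delta}$,*
$$\int|\nabla(u-U)|^2+\int_{\{U=0\}}|u|+\int_{\Omega^+}\Big(|\nabla(u-U^+)|^2+\big((t^+)^2+|u|\big)\Theta\Big)\le C\varepsilon^2,\tag{2.2}$$
$$\int_{\Omega^+}\big(t^+\Theta+\varepsilon\sqrt\Theta\big)+\int_{\partial\Omega^+}(u\cdot\omega^+)_-\le C\varepsilon^{4/3}.\tag{2.3}$$

*Proof.* We have $\Delta U=N(U)$ outside $O=\Omega^+\cap\Omega^-$, and $|O|\le C\varepsilon$. In $O$, the quantities $|u|$, $t^\pm$ and $|\nabla U^\pm|$ are $O(\varepsilon)$. Test the equation for $u-U$ with $u-U$ times a squared cutoff. Then (2.1) gives (2.2).

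Let $t_1=\varepsilon^{2/3}$. Splitting at $t^+=t_1$ gives $\int t^+\Theta\le C\varepsilon^{4/3}$ and $\int\Theta\le C\varepsilon^{2/3}$. The function $a=(u-U^+)\cdot\omega^+$ satisfies $a_-\le|U^+|+|u|\Theta$. Hence
$$\int_{\partial\Omega^+}a_-\le C\int_{\{0<t^+<t_1\}}\Big(\frac{a_-}{t_1}+|\nabla a|\Big)\le C\Big(t_1^2+\frac{\varepsilon^2}{t_1}+\varepsilon\sqrt{t_1}\Big)\le C\varepsilon^{4/3}.\qquad\square$$

**Lemma 2.3.** *If $z\ge0$ is bounded and subharmonic in $B_1$ and $S$ is a Lipschitz graph, then $\sup_{B_{1-\delta}}z\le C\int_{B_1}\operatorname{dist}(x,S)^2z$.*

*Proof.* The strip $\{\operatorname{dist}(x,S)<c(R-r)\}$ fills at most half of any ball of radius $R-r$. Therefore
$$\sup_{B_r}z\le\tfrac12\sup_{B_R}z+C(R-r)^{-n-2}\int\operatorname{dist}(x,S)^2z ,$$
and the usual iteration concludes. $\square$

A *Signorini solution* is a superharmonic $a\in H^1_{loc}$ that is nonnegative on $\{x_n=0\}$ and harmonic off $\{x_n=0,\ a=0\}$. Its odd part in $x_n$ is harmonic, and its even part $z$ is again a Signorini solution. If $z\not\equiv0$, the following facts are known.

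- **(S1)** The logarithm of the mean of $z^2$ over $\partial B_r$ is convex in $\log r$, and is affine on an interval only if $z$ is homogeneous (Almgren's formula; see [13]).
- **(S2)** $z$ is not homogeneous of a degree in $(2,2+c_n)$, for some $c_n>0$ [7].
- **(S3)** The free boundary of $z$ has dimension at most $n-2$ [13].

**Lemma 2.4 (Linearization).** *Let $\sigma_j\to0$. Let $U_j=U_j^++U_j^-$ be as in Lemma 2.2, uniformly in $j$, with $g_j^+=-g_j^-$ or $U_j^-\equiv0$. Assume $g_j^\pm\to0$ in $C^1$, and $U_j^\pm\to h^\pm$, $\omega_j^\pm\to\mathbf e^\pm$ uniformly, on each side that is present. Let $u_j$ be solutions and $\varepsilon_j\to0$, and suppose that $v_j=(u_j-U_j)/\varepsilon_j$ is bounded in $L^2(B_1)$.*

*Then a subsequence converges in $L^2_{loc}$ to some $v\in H^1_{loc}$. On each side that is present,*
$$v=a^\pm\mathbf e^\pm+x_n^2\,b^\pm,\qquad b^\pm\perp\mathbf e^\pm,$$
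*where $a^\pm$ is harmonic and $b^\pm(x',\pm|y|)$ is harmonic in the unit ball of $\mathbb R^{n-1}\times\mathbb R^5$. Moreover:*

- *(0) If $U_j^-\equiv0$, then $v=0$ in $\{x_n\le0\}$.*
- *(I) If $\mathbf e^+\ne\mathbf e^-$, then $v=0$ on $\{x_n=0\}$.*
- *(II) If the $\omega_j^\pm$ are restrictions of one map $\omega_j\to\mathbf e$ in $C^2$, then $v\cdot\mathbf e$ is a Signorini solution.*

*Proof.* By subharmonicity and (2.2), $v_j$ is locally bounded in $L^\infty\cap H^1$. Off the plane, the limit solves $\Delta v=2x_n^{-2}v^\perp$, where $v^\perp$ is the component orthogonal to $\mathbf e^\pm$. Fatou's lemma in (2.2) gives $v^\perp/x_n\in L^2_{loc}$. So $v^\perp$ has zero trace, and $b^\pm$ is a finite energy solution of $\operatorname{div}(x_n^4\nabla b^\pm)=0$. This gives the representation.

By (2.3), the traces of $a^\pm$ are nonnegative. Hence $v=|v|\mathbf e^+=|v|\mathbf e^-$ on the plane, which gives (I). Case (0) follows from (2.2).

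In case (II), $\omega_j\cdot(N(u_j)-N(U_j))\le C\sigma_j|u_j-U_j|$ a.e. So $\Delta(v_j\cdot\omega_j)\le o(1)$ in $L^2_{loc}$, and $a=v\cdot\mathbf e$ is superharmonic. In the open set $\{a>0\}$, the subharmonic function $|v|$ locally equals $a+O(x_n^4)$. Test with $\eta(x')\chi(x_n/s)$ and let $s\to0$. This shows that $\Delta a\ge0$ there. $\square$

## 3. An energy decay estimate and points of infinite order

In this section we discard sets of dimension $n-2$ until only regular points and points of infinite order remain. The first step uses a counting argument in the style of Cheeger and Naber [6].

**Proposition 3.1.** *Outside a set of dimension at most $n-2$, every $y\in\Gamma_0$ either has a half-space blow-up or satisfies*
$$|u(y+x)-h_y(x)|\le C|x|^{2+\alpha}\quad\text{for }|x|\le 1/C,\tag{3.1}$$
*where $h_y$ is a double-plane solution, and $C$ and $\alpha\in(0,1)$ depend on $y$.*

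*Proof.* We work in a compact subset of $D$. Put
$$\Psi(y,r)=r^{-n-4}\int_{B_{10r}(y)}|\psi_y|^2 .$$
Let $\mu(y,r)$ be the second largest eigenvalue of the form $\xi\mapsto r^{-n-2}\int_{B_{4r}(y)}|\xi\cdot\nabla u|^2$. Note that $\psi_y-\psi_z=(z-y)\cdot\nabla u$. Hence a set $A\ni y$ of diameter at most $2r$ lies within distance
$$Cr\big(\sup\nolimits_A\Psi(\cdot,r)/\mu(y,r)\big)^{1/2}\tag{3.2}$$
of an $(n-2)$-plane. Fix a small $\lambda>0$.

**Claim 1.** *The points at which no blow-up depends on just one variable form a set of dimension at most $n-2$.*

At such a point, $\liminf_{r\to0}\mu>0$ and $\Psi\to0$. So these points form a countable union of sets on each of which $\mu\ge c$ and $\Psi\le\lambda^3c$ for all $r\le c$, with some $c>0$. By (3.2), the part of such a set in a small ball of radius $r$ is covered by $C\lambda^{2-n}$ balls of radius $\lambda r$. Iterate, and then let $\lambda\to0$.

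A one-dimensional blow-up is a half-space or a double-plane solution. Let $S$ be the set of points with a double-plane blow-up. All double-plane solutions have the same energy $\alpha_n$, twice that of a half-space solution. Thus $\mathcal W=W-\alpha_n\ge0$ on $S$.

**Claim 2.** *For $y\in S$, $\ \mathcal W(y,r)\le C(\Psi(y,r)+\mu(y,r)+r^2)$.*

Rescale $B_r(y)$ to $B_1$ and take $e_n$ as the top eigenvector. Put $\epsilon^2=\Psi+\mu$. We may assume that $\epsilon$ and $r$ are small. For $|t|<2$, let $\bar u(t)$ be the mean of $u(\cdot,t)$ over $B_2'$. Then $u-\bar u$ and $t\bar u'-2\bar u$ are $O(\epsilon)$ in $L^2$. By Hardy's inequality, $u$ is within $C\epsilon$ in $L^2(B_2)$ of a map equal to $\frac12x_n^2\mathbf a^\pm$ for $\pm x_n>0$.

Compactness and $W\ge\alpha_n$ show that both $|\mathbf a^\pm|$ are close to $1$. Testing the equation away from the plane then gives $|\mathbf a^\pm|=1+O(\epsilon+r^2)$. So $\|u-h\|_{L^2(B_2)}\le C(\epsilon+r^2)$ for a double-plane solution $h$. Integration by parts gives
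$$\mathcal W=\int_{B_1}\big(|\nabla(u-h)|^2+2(|u|-u\cdot\hat h)\big)-2\int_{\partial B_1}|u-h|^2+O(r^2).$$
The Caccioppoli inequality furnished by (2.1) bounds this by $C(\epsilon^2+r^2)$.

**Claim 3.** *Outside a set of dimension at most $n-2$, points of $S$ satisfy $\mathcal W(y,r)\le Cr^{\alpha}$ for some $\alpha>0$.*

Let $r_j=\lambda^jr_0$ with $r_0$ small. Let $M_l=(1-\lambda^3)^lM_0$, where $M_0\ge1$ bounds $\mathcal W(\cdot,10r_0)$. Put $l_0(y)=0$. Put $l_{j+1}=l_j+1$ if $\mathcal W(y,10r_{j+1})\le M_{l_j+1}$, and $l_{j+1}=l_j$ otherwise. Then $\mathcal W(y,10r_j)\le M_{l_j}$ for all $j$.

If $l_{j+1}=l_j=l$, monotonicity gives $\Psi(y,r_j)\le C\lambda^3M_l$ and $\mathcal W(y,r_j)\ge M_l/2$. Since $r_j^2\le r_0^2M_l$, Claim 2 gives $\mu(y,r_j)\ge cM_l$. By (3.2), the points with $l_{j+1}=l_j=l$ in a ball of radius $r_j$ are covered by $C\lambda^{2-n}$ balls of radius $r_{j+1}$.

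There are $2^j$ possible sequences $(l_0,\dots,l_j)$. So $\{l_j\le\gamma j\}$ is covered by $O(C^j\lambda^{-(n-2+2\gamma)j})$ balls of radius $r_j$. The points that belong to infinitely many of these sets have dimension at most $n-2+2\gamma+C/|\log\lambda|$. At all other points $\mathcal W$ decays like a power. Let $\gamma,\lambda\to0$.

By monotonicity and dyadic summation, power decay of $\mathcal W$ makes the rescalings converge in $L^2(\partial B_1)$ at a power rate. Interpolation with their Lipschitz bound gives (3.1). $\square$

Suppose that (3.1) holds at $0$, with $h_0=h$ and $\nu=e_n$. Let $U[g,\mathbf a]$, $L_0$ and $\kappa_0$ be as in Appendix B. Define $\mathcal M_r$ as the set of solutions equal to $U[g,\mathbf a^+]$ above the graph of $g$ and to $U[g,\mathbf a^-]$ below it, where the data satisfy the following conditions.

- $g$ and $\mathbf a^\pm\perp\mathbf e^\pm$ are holomorphic in the complex ball of radius $2L_0r$, with $|g|/r+|\mathbf a^\pm|\le\kappa_0$.
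- $g$, $\nabla g$ and $\mathbf a^\pm$ vanish at $0$.
- $\mathbf a^+=\mathbf a^-$ if $\mathbf e^+=\mathbf e^-$.

By the Schwarz lemma, $\mathcal M_r\subset\mathcal M_{r'}$ for $r'<r$. So
$$\varepsilon(r)=\inf_{U\in\mathcal M_r}\|u-U\|_{L^\infty(B_r)}$$
is nondecreasing. It is $O(r^{2+\alpha})$ by (3.1).

**Definition 3.2.** Such a point has *infinite order* if $\varepsilon(r)=O(r^k)$ for every $k$.

Let $\mathcal C$ be the $s$-dimensional Hausdorff content defined with dyadic cubes. Given a set $S$ in the unit cube, call a dyadic cube $Q$ of side $\ell(Q)$ *thick* if $\mathcal C(S\cap Q)=\ell(Q)^s$.

**Lemma 3.3.** *For all $y\in S$ outside a set of dimension at most $s$, the generations in which the cube containing $y$ is thick have positive lower density.*

*Proof.* If $Q$ is not thick, $\mathcal C(S\cap Q)$ is the sum of the contents in its children. This has two consequences. First, the points with finitely many thick cubes form a set of $\sigma$-finite $\mathcal H^s$-measure. Second, the maximal thick subcubes $Q'$ of any cube $Q$ satisfy $\sum\ell(Q')^s\le\ell(Q)^s$.

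Let $\mathcal G_i$ be the family of thick cubes with exactly $i$ thick strict ancestors. By induction, $\sum_{\mathcal G_i}\ell(Q)^s\le2^{ni}$. Consider a point with infinitely many thick cubes, of lower density less than $\gamma$. For infinitely many $i$, it lies in a cube of $\mathcal G_i$ with $\ell(Q)\le2^{-i/\gamma}$. These cubes satisfy $\sum\ell(Q)^{s+(n+1)\gamma}\le2^{-i}$. So such points have dimension at most $s+(n+1)\gamma$. Let $\gamma\to0$. $\square$

**Proposition 3.4.** *Outside a set of dimension at most $n-2$, every point satisfying (3.1) has infinite order.*

*Proof.* By countable decomposition, it suffices to treat a set $S$ on which (3.1) holds with fixed $C,\alpha$, and on which $\mathbf e_y^+=\mathbf e_y^-$ either never (case I) or always (case II). Fix $s>n-2$ and a point of $S$ as in Lemma 3.3. Call it $0$. Let $r_j=4\sqrt n\,\ell(Q_j)\to0$, where the $Q_j$ are its thick cubes. We shall find $c>0$ such that
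$$\varepsilon(cr_j)=o(\varepsilon(r_j)).\tag{3.3}$$
Since $\varepsilon$ is monotone and thick generations have positive lower density, (3.3) implies infinite order. We may assume $\varepsilon(r)>0$ and pass to subsequences.

Rescale $B_{r_j}$ to $B_1$. We obtain solutions $u_j$, and almost optimal $U_j$, at distance $\varepsilon_j\to0$ from each other. As $U_j\to h$, Montel's theorem shows that the data of $U_j$ tend to $0$ in the complex ball of radius $L_0$. So Lemma 2.4 applies and gives a limit $v$. The sets $r_j^{-1}S\cap B_{1/4}$ have content bounded below. Their closures therefore converge to a compact set $K\subset\{x_n=0\}$ with $\mathcal H^s(K)>0$.

Fix $2<\lambda<2+\min(\alpha,c_n)$.

**Claim.** *For each $y\in K$ we have $v=\dot h+O(|x-y|^\lambda)$ in the $L^2$-mean, where*
$$\dot h=\big(a_0+a'\cdot(x'-y')\big)x_n\mathbf e^\pm+x_n^2\,b_0^\pm,\qquad b_0^\pm\perp\mathbf e^\pm,$$
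*has constant coefficients. In case II, $b_0^+=b_0^-$. If $y=0$, then $\dot h=0$.*

Take $y_j\in r_j^{-1}S$ with $y_j\to y$. Apply to $U_j$ a rigid motion of $\mathbb R^n$ and a rotation of $\mathbb R^m$ on each side, using the same rotation in case II. Choose these motions, of minimal size $\tau_j\to0$, so that the resulting solution $\tilde U_j$ vanishes at $y_j$ and has the same blow-up there as $u_j$. Let $n_j(\rho)$ be the $L^2$-mean of $|u_j-\tilde U_j|$ on $B_\rho(y_j)$. Then $n_j(\rho)\le o(1)\rho^{2+\alpha}$.

We show, by a three-annulus argument as in [19], that for large $j$
$$n_j(\rho/2)\le2^{-\lambda}n_j(\rho)\quad\text{for all dyadic }\rho\le1/2 .\tag{3.4}$$
If (3.4) fails at some radius, the decay of $n_j$ gives a radius $\rho$ such that it fails at $\rho$ and holds at $\rho/2$. Rescale $B_\rho(y_j)$ to $B_1$ and normalize. Lemma 2.4 gives a limit whose means satisfy
$$n(1)\le2^\lambda,\qquad n(1/2)=1,\qquad n(1/4)\le2^{-\lambda}.$$
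Now $n(r)^2$ is the sum of a power series in $r^2$ with nonnegative coefficients and, in case II, the squared mean of an even Signorini solution. Both are log-convex in $\log r$. So both are multiples of $r^{2\lambda}$ on $[1/4,1]$. By (S1), (S2) and $\lambda\notin\mathbb N$, both vanish, a contradiction.

Thus $n_j(\rho)\le C(\varepsilon_j+\tau_j)\rho^\lambda$. If $\tau_j\ne0$, then $(\tilde U_j-U_j)/\tau_j$ converges to a nonzero map of the form $\dot h$. No such map is $O(|x-y|^\lambda)$. So $\tau_j\le C\varepsilon_j$, and the Claim follows. For $y=0$ we take $y_j=0$ and $\tau_j=0$.

By the Claim, $z=a^+(x',|x_n|)+a^-(x',-|x_n|)$ is $O(|x-y|^\lambda)$ at every $y\in K$. Suppose $z\not\equiv0$. In the interior of the zero set of $z(\cdot,0)$, the one-sided normal derivative is analytic and vanishes on no open set. In case I this interior is the whole disc. In case II its boundary is controlled by (S3). Either way $\dim K\le n-2$, which is false. So $z\equiv0$. In case II, the analytic map $(b^+-b^-)(\cdot,0)$ vanishes on $K$, and hence identically.

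Put $\dot g=-\partial_na^\pm(\cdot,0)$, which is the same on both sides, and $\dot{\mathbf a}^\pm=2b^\pm(\cdot,0)$. These functions are holomorphic in a fixed complex ball. By the Claim at $0$, they satisfy the normalization in the definition of $\mathcal M_r$. Adding $\varepsilon_j(\dot g,\dot{\mathbf a}^\pm)$ to the data of $U_j$ gives $U_j'\in\mathcal M_c$ for a fixed small $c$. By Lemma B.1, $(U_j'-U_j)/\varepsilon_j\to v$ in $L^2(B_{2c})$. Since $|u_j-U_j'|$ is subharmonic, (3.3) follows. $\square$

## 4. Hodograph transform and complex continuation

In this section we study one-sided solutions. Let $h^+=\frac12(x_n)_+^2(1,0,\dots,0)$. A *$\kappa$-sheet* in $B_r$ is a solution $U$ with $|U-h^+|\le\kappa r^2$ in $B_r$ and $\sigma r^2\le\kappa$. Throughout, $\kappa$ is small depending on $\delta$.

We describe a sheet by $V=(\varphi,q)$, defined for $t>0$ by
$$U\big(x',t+\varphi(x',t)\big)=\tfrac12t^2\big(1,q(x',t)\big).$$
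Put $J=1+\varphi_t$, $\langle q\rangle=\sqrt{1+q\cdot q}$, and
$$A=\begin{pmatrix}J\,\mathrm{Id}&-\nabla'\varphi\\-\nabla'\varphi^T&(1+\nabla'\varphi\cdot\nabla'\varphi)/J\end{pmatrix}.$$
In the coordinates $(x',t)$, the Laplacian is $J^{-1}\operatorname{div}(A\nabla\,\cdot)$. The equation for $U^1$ and the identity $\operatorname{div}((U^1)^2\nabla q)=0$ become
$$\mathcal F(V):=\Big(-\operatorname{div}(t^2Ae_n)+tA_{nn}+tJ\,\frac{f(\sigma t^2\langle q\rangle/2)}{\langle q\rangle},\ \ \operatorname{div}(t^4A\nabla q)\Big)=0.\tag{4.1}$$

Write $\|\cdot\|_r$ for the norm of $C^{1,1/2}(B_r^+)$. We have $\mathcal F=\mathcal L_0+\mathcal N$, where
$$\mathcal L_0V=\big(\operatorname{div}(t^2\nabla\varphi),\ \operatorname{div}(t^4\nabla q)\big).$$
By (1.3), $\mathcal N$ is holomorphic in $(V,\sigma)$ with values in the space $\mathcal Y$ of Appendix A, and $\mathcal N=O(\|V\|^2+|\sigma|)$. The linearized system, and the system for the difference of two solutions, have the form treated in Lemma A.2.

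The first statement is a quantitative form of the theory of regular points in [1, 9, 14].

**Proposition 4.1.** *For a $\kappa$-sheet in $B_1$, we have $\{U\ne0\}=\{x_n>g(x')\}$ in $B_{1-\delta}$, where $g=\varphi(\cdot,0)$. Moreover,*
$$\|V\|_{1-\delta}\le C\kappa,\qquad t^{1/2}|D^2\varphi|+t|D^2q|\le C\kappa .$$

*Proof.* Consider the exact planar solutions $\Pi=H(x\cdot\nu-b)\mathbf e$, where $H=0$ on $(-\infty,0]$ and $H''=f(\sigma H)$ on $(0,\infty)$. In case (0) of Lemma 2.4, the limit is a first variation of this family up to $O(|x|^3)$.

By compactness there is therefore $\theta>0$ with the following property. If $|U-\Pi|\le\varepsilon$ in $B_1$, the plane of $\Pi$ contains the centre, and $\varepsilon,\sigma$ are small, then $|U-\Pi'|\le\theta^{5/2}\varepsilon$ in $B_{2\theta}$ for some $\Pi'$ with parameters within $C\varepsilon$ of those of $\Pi$.

Iterate this, keeping the centres on a fixed vertical line. They converge to a point $y=(y',g(y'))$ with $|U-\Pi_y|\le C\kappa|x-y|^{5/2}$. By non-degeneracy, $U=0$ below $y$. At height $t$ above $y$, interior estimates give $|D^k(U-\Pi_y)|\le C\kappa t^{5/2-k}$ for $k\le2$.

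So $T=\sqrt{2U^1}$ satisfies $|\nabla T-e_n|+t^{1/2}|D^2T|\le C\kappa$, which gives the bounds for $\varphi$. We also get $|q|+t^{1/2}|\nabla q|\le C\kappa$. Lemma A.2 and interior estimates give the bounds for $q$. $\square$

The next lemma combines the parameter trick for analyticity [2, 14] with complex scaling [20]. It is essential later that the loss of radius is arbitrarily small.

**Lemma 4.2 (Continuation).** *Let $V,V'$ solve (4.1) in $B_1^+$, with $\|V\|_1+\|V'\|_1+|\sigma|\le\kappa$. Let $\dot V\in C^{1,1/2}$ solve $D\mathcal F(V)\dot V=0$. All these objects may be complex.*

*(a) The map $(\zeta,\xi)\mapsto V(e^\zeta\,\cdot+(\xi,0))\in C^{1,1/2}(B^+_{1-\delta})$ continues holomorphically to a fixed neighbourhood of $i[-\pi,\pi]\times\{0\}$ in $\mathbb C\times\mathbb C^{n-1}$, with bound $C\kappa$. The same holds for $\dot V$, with bound $C\|\dot V\|_1$. For small $(\zeta,\xi)$, the balls $B_{1-\delta}\Subset B_1$ may be replaced by any two compactly nested bounded open sets.*

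*(b) The traces on $\{t=0\}$ satisfy $[\varphi]_{1-\delta}\le C\kappa$, $\ [\dot\varphi]_{1-\delta}\le C\|\dot V\|_1$, and*
$$[\varphi'-\varphi-\dot\varphi]_{1-\delta}\le C\big(\|V'-V-\dot V\|_1+\|\dot V\|_1^2\big).$$

*Proof.* Take radial cutoffs $\psi,\chi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1-\delta}$ and $\chi=1$ near $\operatorname{supp}\psi$. For small real parameters,
$$\Phi(x)=e^{\zeta\psi}x+\psi\,(\xi,0)$$
is a diffeomorphism of the half-space. Let $\mathcal L_\Phi+\mathcal N_\Phi$ be the pull-back of $\mathcal F$, multiplied by $\det D\Phi$.

For $\xi=0$ and imaginary $\zeta$, we have $\det D\Phi=e^{n\zeta\psi}(1+\zeta|x|\psi')\ne0$. So the coefficients are holomorphic near $i[-\pi,\pi]\times\{0\}$. By Lemma A.1 and a Neumann series, $\mathcal L_\Phi$ has a bounded solution operator there. The contraction principle gives a unique small solution $W$ of
$$W=\mathcal L_\Phi^{-1}\big[(\mathcal L_0-\mathcal L_\Phi)V+\chi\mathcal N(V)-\chi\mathcal N_\Phi(V+W)\big].$$
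The map $\mathcal E_\Phi(V)=V+W$ is defined for all small $V$, whether or not they are solutions. It is bounded and holomorphic in $(V,\zeta,\xi)$.

If $V$ solves (4.1) and the parameters are small and real, then $V\circ\Phi-V$ satisfies the equation for $W$. So $\mathcal E_\Phi(V)=V\circ\Phi$. In the same way, $D\mathcal E_\Phi(V)\dot V=\dot V\circ\Phi$. This proves (a). For small parameters $\mathcal L_\Phi$ is a perturbation of $\mathcal L_0$, and the cutoffs need not be radial.

By (a), the traces are real analytic. For $\theta\in S^{n-2}$, the function $z\mapsto\varphi(z\theta,0)$ continues to $\{0<|z|<1-\delta,\ |\arg z|\le\pi\}$. It agrees with its Taylor series near $0$, so it is holomorphic in the disc. The same holds for $\dot\varphi$. The last estimate is Taylor's formula for $\mathcal E_\Phi$. $\square$

Given a sheet, put $\omega=\hat U$. In hodograph coordinates, define
$$LY=\operatorname{div}(A\nabla Y)-J\,DN(U)Y,\qquad \|Y\|_*=\int t^2|Y| .$$
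Here
$$DN(U)=\frac{f(\sigma|U|)}{|U|}(\mathrm{Id}-\omega\otimes\omega)+\sigma f'(\sigma|U|)\,\omega\otimes\omega\ge0 .$$
A *Jacobi field* is a solution $Y\in H^1$ of $LY=0$ that vanishes on $\{t=0\}$. In physical coordinates we extend it by zero. To any $Y$ we associate $\dot V=(\dot\varphi,\dot q)$ and $\gamma Y$ by
$$Y=\tfrac12t^2(0,\dot q)-\dot\varphi\,J^{-1}\partial_tU,\qquad\gamma Y=-\dot\varphi(\cdot,0).\tag{4.2}$$
So $Y$ is the variation of $U$ produced by $\dot V$, and $\gamma Y$ is the downward displacement of the free boundary.

**Lemma 4.3.** *Let $U$ be a sheet with $\|V\|_1\le C\kappa$.*

*(a) If $Y\in H^1(B_1^+)$ vanishes on $\{t=0\}$ and $|LY|\le Mt^2$, then $\|\dot V\|_{1-\delta}\le C(\|Y\|_*+M)$. In particular, $[\gamma Y]_{1-\delta}\le C\|Y\|_*$ for Jacobi fields.*

*(b) For another sheet $U'$, $\ \|V-V'\|_{1-\delta}+[g-g']_{1-\delta}\le C\|U-U'\|_{L^\infty(B_1)}$.*

*(c) If $Y$ is a Jacobi field with $\|Y\|_*\le\varepsilon$ small, there is a sheet $U'$ in $B_{1-\delta}$ with*
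$$|U'-U-Y|\le C\varepsilon^2,\qquad[g'-g+\gamma Y]_{1-2\delta}\le C\varepsilon^2 .$$

*Proof.* (a) By Hardy's inequality and Proposition 4.1, $\dot V\in H^1(t^2)\times H^1(t^4)$. Write $LY=(\phi^1,\phi')$. Differentiating the derivation of (4.1) gives
$$D\mathcal F(V)\dot V=\big(-t\phi^1,\ 2t^2(\phi'-q\phi^1)\big).$$
The set $\{t=0\}$ has zero capacity for these weights. So Lemma A.2 applies, and then Lemma 4.2.

(b) On vertical lines, $|\partial_nU|\le C\partial_nU^1$ and $\partial_nU^1\simeq t$. Hence $t|\varphi-\varphi'|+t^2|q-q'|\le C\|U-U'\|_\infty$. Apply Lemma A.2 to $V-V'$, and then Lemma 4.2(b).

(c) With a cutoff $\chi$, solve
$$\mathcal L_0W=-\chi\big[\mathcal N(V+\dot V+W)-\mathcal N(V)-D\mathcal N(V)\dot V\big]$$
by contraction. Then $\|W\|\le C\varepsilon^2$, and $V'=V+\dot V+W$ solves (4.1) where $\chi=1$. The corresponding $U'$, extended by zero, is a $C^{1,1}$ solution. Taylor's formula and Lemma 4.2(b) give the two estimates. $\square$

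We say that $U'$ in (c) is obtained by *integrating* $Y$.

## 5. Positivity of the linear response

In this section we show that the second sheet acts on the first through a nonnegative boundary source, and we determine the sign of its effect.

Let $U$ be a sheet with $\|V\|_1\le C\kappa$. For a Lipschitz function $w$ compactly supported in $B_1'$, let $P[w]$ solve $LP[w]=0$ in $B_1^+$, with boundary values $w\omega$ on the flat part and $0$ on the rest. It exists by Hardy's inequality, because $DN(U)\omega$ is bounded. Let $\mathcal H[w]$ be the corresponding scalar solution for $\operatorname{div}(A\nabla\,\cdot)$.

By [16], the Green function of the latter operator satisfies
$$\mathcal G(x,z)\le C\operatorname{dist}(z,\partial B_1^+)|x-z|^{1-n},\qquad|\nabla_z\mathcal G(x,z)|\le C|x-z|^{1-n}.$$
For $w\ge0$, the gradient estimate and (4.1) give $|L(\mathcal H[w]\omega)|\le C\kappa\,\mathcal H[w]/\operatorname{dist}(\cdot,\partial B_1^+)$. Kato's inequality $\operatorname{div}(A\nabla|Y|)\ge-|LY|$ therefore yields
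$$|P[w]|\le\mathcal H[w]\le C\int\frac{w(y)\,dy}{|x-y|^{n-1}},\qquad|P[w]-\mathcal H[w]\omega|\le C\kappa\int\frac{w(y)\,dy}{|x-y|^{n-2}}.\tag{5.1}$$
In particular, $\|P[w]\|_*\le C\|w\|_{L^1}$ for $w$ of any sign.

**Proposition 5.1 (Positivity).** *Let $w\ge0$ be supported in $\{\frac12\le|y|\le\varrho\}$, where $\varrho\le1-\delta$. Then, for every even $k\ge10$,*
$$\ell_k(\gamma P[w])\ge c\,\varrho^{-k}\int w .$$
*Both $c>0$ and the required smallness of $\kappa$ are independent of $k$.*

*Proof.* Fix $k$. By a partition of unity, we may assume that $\int w=1$ and that $w$ is supported in an arbitrarily small neighbourhood of a point $y$. All points used below are at distance at least a fixed multiple of $1/k$ from $y$. We write $o(1)$ for quantities that tend to $0$ with $\kappa$, uniformly in $k$, once this neighbourhood is small enough.

Let $K=\gamma P[w]$. For the flat sheet and a point mass at $y$, the corresponding function is
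$$K_0(x')=c_n\Big(|x'-y|^{-n}-|y|^{-n}\big|x'-y/|y|^2\big|^{-n}\Big).$$
The mean of $|r\theta-\hat y|^{-n}$ over $\theta\in S^{n-2}$ is ${}_2F_1(\frac n2,\frac32;\frac{n-1}2;r^2)$. For even $k$, its coefficient of $r^k$ is positive and comparable to $k$. So
$$\ell_k(K_0)\simeq k\,|y|^{-n-k}(1-|y|^{n+2k})\ge c\,k\,|y|^{-k}.$$
Dilate so that $|y|=1$, and put $R=K-K_0$. It suffices to show that $|\ell_k(R)|\le o(1)\,k$.

**Claim 1.** *$|R(x')|\le o(1)|x'-y|^{-n}$ for real $|x'|\le1+\delta/2$.*

At every scale about $y$, Schauder estimates and compactness show that $\mathcal G$ converges to the flat Green function as $\kappa\to0$. The convergence is in $C^1$ up to the flat boundary, away from the pole. With (5.1), this shows that $P[w]$ differs from its flat counterpart by $o(1)|x-y|^{1-n}$. By Lemma 4.3(a), the rescaled functions $\dot\varphi$ are bounded in $C^{1,1/2}$. So their traces converge as well.

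**Claim 2.** *There is a small $c=c(\delta)>0$ such that*
$$H(\mu,\zeta,\theta)=R(Z),\qquad Z=y+(1+\mu)(\zeta\theta-y),\qquad\theta\in S^{n-2},$$
*continues holomorphically in $(\mu,\zeta)$, and smoothly in $\theta$, to*
$$|\mu|\le c,\qquad\zeta\in\mathcal S=\{\rho e^{i\vartheta}:\ \rho\le1-\tfrac c4|\sin\vartheta|-\tfrac1k\}.$$
*In this range, $|H|\le o(1)|\zeta\theta-y|^{-n}$.*

The system (4.1) is invariant under adding constants to $\varphi$, and under dilations about boundary points, with a change of $\sigma$. Apply Lemma 4.2(a) with small parameters on the dyadic half-annuli about $y$, intersected with the domain and rescaled to unit size. It shows that
$$V^\mu(x)=\big((1+\mu)^{-1}\varphi,\,q\big)\big(y+(1+\mu)(x-y)\big),\qquad x\in B_1^+,$$
continues to $|\mu|<2c$. So does the analogous $\dot V^\mu$ associated with $P[w]$. They solve (4.1) and its linearization with parameter $(1+\mu)^2\sigma$, and they keep their scale-invariant bounds.

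By the symmetry $(\zeta,\theta)\mapsto(-\zeta,-\theta)$, we may assume $\operatorname{Re}\zeta\ge0$. In that part of $\mathcal S$ we have $\operatorname{Re}(1-\zeta)\ge c'|1-\zeta|$ and $|1-\zeta|\ge1/k$. So, for some $\delta'=\delta'(c)$, this part is covered by the discs
$$|\zeta-(1-s)|<(1-3\delta')s,\qquad 1/k\le s\le1 .$$

The half-ball with centre $(1-s)\theta$ and radius $(1-\delta')s$ is at distance comparable to $s+|\theta-y|$ from $y$. Apply Lemma 4.2(b) on this half-ball to the complex solutions $V^\mu,\dot V^\mu$, and to their flat counterparts. This continues $H$ to the disc of radius $(1-2\delta')s$ about $1-s$, with
$$|H|\le C(s+|\theta-y|)^{-n}\le C|\zeta\theta-y|^{-n}.$$
The continuations agree on overlaps because the discs have real centres. The parameter $\xi$ in Lemma 4.2(a) gives the same continuation for tangential derivatives, and hence smoothness in $\theta$.

Finally, apply the two-constants theorem in $\mu$ and then in $\zeta$. By Claim 1, it improves the constant $C$ to $o(1)$ on the smaller discs.

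**Claim 3.** *$|\ell_k(R)|\le o(1)\,k$.*

Put $dZ=dZ_1\wedge\dots\wedge dZ_{n-1}$. The identity $dH\wedge dZ=0$ holds for small $(\mu,\zeta)$, where $R$ is holomorphic. By continuation it holds everywhere. Near $\zeta\in\partial\mathcal S$, the quotient $Z\cdot Z/\zeta^2$ is close to $1$, so $(Z\cdot Z)^{1/2}$ has a branch close to $\zeta$. Thus
$$\Omega=H\,(Z\cdot Z)^{-(k+n-1)/2}\,dZ$$
is a closed form. By Cauchy's formula, its integral over $\{\mu=0\}\times\partial\mathcal S\times S^{n-2}$ is $2\pi i|S^{n-2}|\,\ell_k(R)$.

Put $b=\theta\cdot y$ and $p=1-b/\zeta$. By Stokes' theorem, we may integrate instead over the graph
$$\mu=c\,\bar p/(|p|+1/k).$$
On $\partial\mathcal S$ we have
$$|\sin\vartheta|\le|p|,\qquad|\zeta^2-1|+(1-b^2)\le C(|p|+1/k).$$
Also
$$Z\cdot Z/\zeta^2=1+2\mu p+\mu^2(2p+\zeta^{-2}-1).$$
For small $c$, the real part of the right-hand side is at least
$$1+\frac{c|p|^2}{|p|+1/k}\ge1+c|\sin\vartheta|-\frac ck .$$
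Therefore $|Z\cdot Z|\ge1-C/k$, and the power of $Z\cdot Z$ in $\Omega$ is bounded independently of $k$.

On the graph,
$$dZ=(1+\mu)^{n-2}\Big(1+\mu+\zeta p\,\partial_\zeta\mu-\frac{1-b^2}\zeta\,\partial_b\mu\Big)\zeta^{n-2}\,d\zeta\wedge d\theta,$$
where $\partial_\zeta$ is taken along $\partial\mathcal S$. The derivatives of $\mu$ are $O((|p|+1/k)^{-1})$, so this Jacobian is bounded. By Claim 2,
$$|\ell_k(R)|\le o(1)\int_{S^1\times S^{n-2}}\big(|e^{i\vartheta}\theta-y|+1/k\big)^{-n}\le o(1)\,k.\qquad\square$$

Fix a double-plane solution $h=h^++h^-$ with $\nu=e_n$. A *pair* in $B_r$ consists of $\kappa$-sheets $U^\pm$ relative to $h^\pm$. The preceding results apply to each of them after an orthogonal map of $\mathbb R^m$ and, for $U^-$, a reflection in $x_n$. Their positivity sets are $\{\pm x_n>g^\pm\}$. We call $G=g^++g^-$ the *gap*. It may have either sign.

**Lemma 5.2 (Linear response).** *Let $u$ be a solution and $U^\pm$ a pair in $B_{1+2\delta}$. Assume $|u-U^+-U^-|\le\varepsilon$ there and $|G|\le\varepsilon$ in $B'_{1+\delta}$. In the hodograph coordinates of $U=U^+$, put*
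$$v=u-U,\qquad w=(u\cdot\omega)_+\big|_{t=0}.$$
*Let $\psi\in C_c^\infty(B_1)$. Then there is $Y\in H_0^1(B_1^+)$, which is a Jacobi field where $\psi\equiv1$, such that*
$$\|Y\|_{H^1}\le C\varepsilon,\qquad\|\psi v-P[\psi w]-Y\|_*\le C\varepsilon^{4/3}.$$

*Proof.* Let $Y\in H_0^1$ solve $LY=L(\psi v)-\psi Lv$. The bound on $Y$ follows from (2.2).

We have $J^{-1}Lv=N(u)-N(U)-DN(U)v$. The component of this vector along $\omega$ is $O(\Theta+\varepsilon^2)$. Its orthogonal component is
$$\hat u^\perp\big(f(\sigma|u|)-f(\sigma|U|)\,|u|/|U|\big)=O(\varepsilon\sqrt\Theta/t^2).$$

Given $\phi$ with $|\phi|\le t^2$, let $\Psi\in H_0^1$ solve $L\Psi=\phi$. By Lemma 4.3(a) and (4.2), $\Psi$ is $C^1$ up to $\{t=0\}$ near $\operatorname{supp}\psi$, and there
$$|\Psi|\le Ct,\qquad|\Psi^\perp|\le Ct^2,\qquad A_{nn}\partial_t\Psi|_{t=0}=a\,\omega\ \text{ with }|a|\le C .$$
Green's formula gives
$$\int(\psi v-P[\psi w]-Y)\cdot\phi=\int\psi\,\Psi\cdot Lv+\int_{\{t=0\}}\psi\,a\,(u\cdot\omega)_- .$$
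By (2.3), the right-hand side is $O(\varepsilon^{4/3})$. Take the supremum over $\phi$. $\square$

## 6. A weighted inequality and unique continuation

In this section we prove that points of infinite order are analytic. Fix $\delta\le1/10$, and put $R_j=e^{-j\delta}$ for real $j\ge0$. Fix $\kappa$ so that Sections 4 and 5 apply with relative losses of radius much smaller than $\delta/10$. Define
$$E(r)=\min\Big\{r^{-2}\|u-U^+-U^-\|_{L^\infty(B_r)}+r^{-1}[G]_{R_{0.1}r}:\ U^\pm\text{ a pair in }B_r\Big\}.$$
The minimum exists by compactness and Lemma 4.3(b). Put $E_j=E(R_j)$.

**Proposition 6.1 (Weighted inequality).** *There are $\kappa_1,k_0,C$, depending on $\delta$, with the following property. Suppose that $\sigma\le\kappa_1$, and that $|u-h|\le\kappa_1R_j^2$ in $B_{R_j}$ and $E_j\le\kappa_1$ for $j=0,\dots,I$. Then, for every even $k\ge k_0$,*
$$\max_{j\le I}R_j^{1-k}E_j\le Ce^{6\delta k}\Big(E_0+R_I^{1-k}E_I+\sum_{j\le I}R_j^{1-k}E_j^{4/3}\Big).\tag{6.1}$$

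*Proof.* Let $U_j^\pm$ be a minimizing pair for $E_j$, with gap $G_j$. Evaluating $u$ on its two graphs gives $|g_j^\pm|\le C\sqrt{\kappa_1}R_j$. Hence $|U_j^\pm-h^\pm|\le C\kappa_1R_j^2$ in $B_{R_{j+0.1}}$. For $\kappa_1\ll\kappa$, this pair and its perturbations below are therefore admissible on the next four balls. In particular, $E_{j+1}\le CE_j$.

Choose radial cutoffs $0\le\psi_j\le1$, equal to $1$ in $B_{R_{j+0.4}}$ and supported in $B_{R_{j+0.3}}$. For each of the two sheets $U_j^\pm$, with the sign suppressed, define:

- $P_j$ and $P_j'$, its Poisson operators on $B^+_{R_{j+0.2}}$ and on $B^+_{R_{j+1.2}}$;
- $w_j$ and $Y_j$, given by Lemma 5.2 with the operator $P_j$ and the cutoff $\psi_{j+1}$.

Put
$$\tilde G_j=G_j-\sum_\pm\gamma Y_j,\qquad s_j=R_j^{-n-1}\sum_\pm\int\psi_{j+1}w_j .$$
Then
$$[\tilde G_j]_{R_{j+2}}\le CR_jE_j,\qquad 0\le s_j\le CE_j .\tag{6.2}$$

**Claim 1.** *For $j<I$, we have $\tilde G_j-\tilde G_{j+1}=K_j+H_j+O_j$, where*
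$$K_j=\sum_\pm\gamma P_j[(\psi_{j+1}-\psi_{j+2})w_j],\qquad H_j=\sum_\pm\gamma(P_j-P_j')[\psi_{j+2}w_j],$$
*and*
$$[K_j]_{R_{j+3}}\le CR_js_j,\quad[H_j]_{R_{j+1.5}}\le CR_j(s_{j+1}+E_j^{4/3}),\quad[O_j]_{R_{j+3}}\le CR_jE_j^{4/3}.$$

Rescale so that $R_j=1$, and put $\varepsilon=E_j$. The sums of the two pairs differ by $O(\varepsilon)$, and both gaps are $O(\varepsilon)$. Evaluating the sums on the graphs shows that all four graphs are within $C\sqrt\varepsilon$ of each other. Between the graphs all four sheets are $O(\varepsilon)$. Hence $|U_j^\pm-U_{j+1}^\pm|\le C\varepsilon$. Lemma 4.3(b) now gives $\|V_j-V_{j+1}\|\le C\varepsilon$. Integrating $\nabla u$ between the graphs and using (2.2), we get
$$\|\psi_{j+2}(w_j-w_{j+1})\|_{L^1}\le C\varepsilon^{3/2}.\tag{6.3}$$
The field defining $H_j$ is a Jacobi field on the whole smaller half-ball. So the bounds for $K_j$ and $H_j$ follow from (5.1), (6.3) and Lemma 4.3(a).

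Add to $Y_j$ the fields defining $K_j$ and $H_j$, and integrate the resulting Jacobi field from $U_j$. Separately, integrate $Y_{j+1}$ from $U_{j+1}$. By Lemma 5.2, the two new sheets equal
$$u-P_j'[\psi_{j+2}w_j]\qquad\text{and}\qquad u-P_{j+1}[\psi_{j+2}w_{j+1}],$$
up to $O(\varepsilon^{4/3})$ in the norm $\|\cdot\|_*$ on $B^+_{R_{j+2.5}}$.

These two Poisson operators act on the same half-ball. By (2.2), $\psi_{j+2}w_j$ has an extension $\tilde w$ with $\|\tilde w\|_{H^1}\le C\varepsilon$. Write each solution with this datum as $\tilde w\omega+Y_0$, with $Y_0\in H_0^1$. By Hardy's inequality, the coercive problem for $Y_0$ depends in a Lipschitz way on $V\in C^1$. So
$$\|(P_j'-P_{j+1})[\psi_{j+2}w_j]\|_{H^1}\le C\varepsilon^2 .$$
The two hodograph maps differ by $O(\varepsilon)$, which contributes another $O(\varepsilon^2)$ in $L^1$. Outside the common domain, the new sheets are $O(\varepsilon^2)$.

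With (6.3) and Lemma 2.3, it follows that the new sheets differ by $O(\varepsilon^{4/3})$ uniformly on a slightly smaller ball. By Lemma 4.3(b) and (c), so do $\tilde G_j-K_j-H_j$ and $\tilde G_{j+1}$ in $[\,\cdot\,]_{R_{j+3}}$. This proves Claim 1.

Let $\mathcal A$ be $e^{5\delta k}$ times the bracket in (6.1).

**Claim 2.** $\sum_{j\le I}R_{j+3}^{1-k}s_j\le C\mathcal A$.

Apply $\ell_k$ in Claim 1. Proposition 5.1 and (6.3) give
$$\ell_k(\tilde G_j)-\ell_k(\tilde G_{j+1})\ge cR_{j+1}^{1-k}s_j-CR_{j+1.5}^{1-k}s_{j+1}-CR_{j+3}^{1-k}E_j^{4/3}.$$
For $k\ge k_0$, we have $CR_{j+1.5}^{1-k}\le\frac c2R_{j+2}^{1-k}$. Sum over $j<I$. The middle terms are absorbed, the left-hand side telescopes, and (6.2) controls the end terms. This proves Claim 2.

We now estimate the Taylor terms of $\tilde G_j$ by telescoping Claim 1. For degree $l\le k$, we sum from $j$ inwards to $I$. For degree $l>k$, we sum from $j$ outwards to $0$. In both cases, $R_{i+3}^{k-l}\le R_{j+3}^{k-l}$ for the indices $i$ that occur. Since $s_{i+1}\le C(s_i+E_i^{4/3})$ by (6.3), Claim 2 and (6.2) give
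$$\sup_{S^{n-2}}|(\tilde G_j)_{(l)}|\le C\mathcal AR_{j+3}^{k-l},\qquad\text{hence}\qquad[\tilde G_j]_{R_{j+3.5}}\le C\mathcal AR_{j+3}^k .$$

Integrate $Y_j$ on both sides to get a pair $W^\pm$. Its gap is $\tilde G_j+O(R_jE_j^2)$. After rescaling to unit size, Lemma 5.2 and (5.1) bound the weighted $L^1$ norm of $z=|u-W^+-W^-|$ by $C(s_j+E_j^{4/3})$.

By (2.1), $\Delta z\ge-C\chi_O$, where $O$ is the overlap of the two sheets. The Newtonian potential of $\chi_O$ is at most $C$ times the supremum of the modulus of the gap. Subtract a multiple of this potential from $z$ and apply Lemma 2.3 to the positive part. We obtain
$$E_{j+4}\le C\big(s_j+E_j^{4/3}+R_j^{-1}[\tilde G_j]_{R_{j+3.5}}\big)\le C\mathcal AR_{j+3}^{k-1}.$$
Together with $E_j\le CE_0$ for $j<4$, this is (6.1). $\square$

**Corollary 6.2.** *Let $0$ have infinite order, and let $\delta=1/10$. Then there is $\beta>0$ such that $E_j\le\exp(-R_j^{-\beta})$ for large $j$.*

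*Proof.* We take $\kappa_0$ so small that the elements of $\mathcal M_r$ are pairs for small $r$. Their gap is zero. So, after an initial rescaling, Proposition 6.1 applies for all $I$, and $m_k=\sup_jR_j^{1-k}E_j$ is finite for all $k$.

Let $k'$ be the least even integer with $k'\ge\frac34k+1$. Letting $I\to\infty$ in (6.1) gives $m_k\le C^k(1+m_{k'})^{4/3}$. Since $\frac43(k'-12)\le k-12$, the numbers $b_k=\log(1+m_k)/(k-12)$ satisfy $b_k\le b_{k'}+C$ for large $k$. Hence $m_k\le k^{Ck}$. Now optimize in $k$. $\square$

To pass from this decay to exact vanishing, we apply (6.1) on balls centred away from $0$, with small $\delta$.

**Theorem 6.3 (Unique continuation).** *If $0$ has infinite order, then near $0$ we have $u=U^++U^-$ for a pair with $G\equiv0$.*

*Proof.* We choose the constants in the following order.

1. Take $\beta$ from Corollary 6.2 and $c_1=c_1(n)\le1$ from Claim 2 below.
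2. Choose $\Lambda>1$ so large that $a=\frac12\Lambda^{-1/\beta}$ satisfies $c_1\Lambda\ge6\log(400a^{-8})$.
3. Put $c_2=\frac12c_1\Lambda^{-320}$, and take $\delta<c_2/40$ with $1/\delta\in\mathbb N$.
4. Rescale so that $\sigma\le\eta^2$ and $|u-h|\le\eta^2|x|^2$ in $B_4$, where $\eta$ is small depending on $\delta$.

We call $u$ *flat* in $B_R(y)$ if $|u-h(\cdot-y)|\le C\eta R^2$ there. We write $E(y,R)$ for the quantity $E(R)$ centred at $y$.

Let $d(x')$ be the least $d\ge0$ for which some $b=b(x')\in[-1,1]$ satisfies
$$\tfrac14(x_n-b)^2-d\le|u|,\qquad|u|+|\nabla u|^2\le4(x_n-b)^2+d\tag{6.4}$$
at all points $(x',x_n)$ with $|x_n|\le1$. The function $d$ is continuous.

**Claim 1.** *If $u$ is flat in $B_\rho(y)$ for $R\le\rho\le2$, then $d\le CR^2E(y,R)$ in $B'_{R/2}(y')$.*

Take $b=g^+(x')$ for a minimizing pair. Since the Laplacians are bounded, interpolation gives $|\nabla(u-U^+-U^-)|\le CR\sqrt{E(y,R)}$. So (6.4) follows from Proposition 4.1 when $|x_n-y_n|\le R/4$. For the other $x_n$, it follows from flatness and the same interpolation.

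**Claim 2.** *Suppose that $u$ is flat in $B_{8R}(y)$, and that $d\le\varepsilon R^2$ in $B'_{8R}(y')$ with $\varepsilon$ small. Then there is a pair of $O(\eta)$-sheets in $B_{4R}(y)$ with*
$$|u-U^+-U^-|\le C\varepsilon^{c_1}R^2,\qquad|\pm g^\pm-b|\le C\varepsilon^{c_1}R\ \text{ in }B_{3R}'(y').$$
*Moreover, $E(y,R)\le C\varepsilon^{c_1}$.*

Rescale to $R=1$ and $y=0$. By (6.4) and the continuity of $u$,
$$\limsup_{z'\to x'}|b(z')-b(x')|\le\sqrt{8\varepsilon},$$
while $|x_n-b|>3\sqrt\varepsilon$ where $|u|\ge40\varepsilon$. So the sign of $x_n-b$ is locally constant on that set. Define
$$u^\pm=\min\Big\{1,\Big(\frac{|u|}{40\varepsilon}-1\Big)_+\Big\}\,u\ \chi_{\{\pm(x_n-b)>0\}}.$$
The set $\{|u|\le80\varepsilon\}$ has measure $O(\sqrt\varepsilon)$, and $|\nabla u|^2\le C\varepsilon$ there. Hence the $u^\pm$ are uniformly Lipschitz, and
$$\Delta u^\pm-N(u^\pm)=\operatorname{div}F_1+F_0,$$
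with $F_0,F_1$ bounded and supported in that set.

Let $U^\pm$ be the solution in $B_7$ with boundary values $u^\pm$. By (2.1), $\|u^\pm-U^\pm\|_{H^1}\le C\varepsilon^{1/4}$. Interpolation gives a uniform bound by a dimensional power of $\varepsilon$ in $B_5$. So the $U^\pm$ are sheets. Comparing their quadratic growth with (6.4) bounds $|\pm g^\pm-b|$, and thus $|G|$ in $B_3'$, by such a power. Since $[G]_2\le C$, the two-constants theorem does the same for $[G]_1$. This proves Claim 2.

If $d\equiv0$ near $0$, the theorem follows by letting $\varepsilon\to0$ in Claim 2. Suppose not. Let $\rho_i$ be the largest $\rho\le1/2$ such that $d\le\exp(-\Lambda^i)$ in $B_\rho'$. Then $\rho_i\downarrow0$. By Corollary 6.2 and Claim 1, which also holds for $\delta=1/10$, we have $\rho_i\ge c\Lambda^{-i/\beta}\ge2a^i$ for $i\ge i_0$.

**Claim 3.** *For arbitrarily large $i$ there is $r\in[a^i,\ a^{-8}\rho_{i+1}]$ such that*
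$$\rho_i-\rho_{i+1}\le3r,\qquad\rho_j-\rho_i\ge\max\{(i-j)r,\ a^j/2\}\quad\text{for }i_0\le j<i .$$

Put $\tilde\rho_i=\rho_i-a^i$ and $T_i=\sqrt{\log(1/\tilde\rho_i)}$. Then $T_i\to\infty$ and $T_i^2\le i\log(1/a)$. For small $\lambda>0$, let $i\ge i_0$ maximize $T_i-\lambda i$. Then $i\to\infty$ as $\lambda\to0$. Since $\lambda(i-i_0)\le T_i$, the number $\mu=\lambda T_i$ is at most $2\log(1/a)$. Maximality gives
$$\tilde\rho_j\ge e^{\mu(i-j)}\tilde\rho_i\quad(i_0\le j<i),\qquad\tilde\rho_{i+1}\ge e^{-3\mu}\tilde\rho_i .$$
So $r=\mu\tilde\rho_i+a^i$ has the stated properties.

Fix such a large $i$, and put $\tau=\Lambda^i$. Note that $\log(1/r)=o(\tau)$. Choose $x'$ with $|x'|=\rho_i$ and $d(x')=e^{-\tau}$. Take $y'$ on the segment $[0,x']$ with $|y'|=\rho_{i+1}-a^8r$, and let $y=(y',b(y'))$. Then $|x'-y'|\le4r$, and
$$\begin{aligned}d&\le e^{-\Lambda\tau}&&\text{in }B'_{a^8r}(y'),\\ d&\le e^{-\Lambda^{-320}\tau}&&\text{in }B'_{320r}(y'),\\ d&\le e^{-\Lambda^j}&&\text{in }B'_{a^j/2}(y'),\quad i_0\le j<i .\end{aligned}\tag{6.5}$$

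**Claim 4.** *$u$ is flat in $B_\rho(y)$ for $a^8r/10\le\rho\le2$.*

By (6.4) at $x_n=0$, we have $|b(y')|\le C\eta\rho_i$. This settles the radii $\rho\ge\rho_i$.

For smaller radii, put $\varrho_l=4^{-l}\rho_i$. By the last line of (6.5), for large $i$ the function $d$ is at most any fixed power of $\varrho_l$ in $B'_{8\varrho_l}(y')$, throughout the required range. So, as long as $u$ is flat in $B_{8\varrho_l}(y)$, Claim 2 gives a pair at scale $\varrho_l$ with relative error at most $\varrho_l$.

Let $\lambda_l$ be the supremum of $|\nabla\varphi|+|q|$ for its two sheets, over the half-ball of radius $3\varrho_l$. Then $\lambda_0\le C\eta$, and
$$|u-h(\cdot-y)|\le C(\lambda_l+\varrho_l)\varrho_l^2\quad\text{in }B_{8\varrho_{l+1}}(y).$$
Lemma 4.3(b) gives $\lambda_{l+1}\le\lambda_l+C\varrho_l$. Hence $\lambda_l\le C\eta+C\rho_i$, and the induction continues. This proves Claim 4.

Now rescale $B_{40r}(y)$ to $B_1$. Let $I$ be the least integer with $320R_I\le a^8$. Then $R_I\ge a^8/400$, and $I$ is independent of $i$. For large $i$, Claims 1, 2 and 4 and (6.5) give
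$$E_j\le e^{-c_2\tau}\quad(j\le I),\qquad E_I\le e^{-c_1\Lambda\tau/2},\qquad E_{1/\delta}\ge c\,e^{-\tau}.$$

Take an even $k\in[2\tau,2\tau+2)$, and let $M$ be the left-hand side of (6.1). Since $R_{1/\delta}=1/e$, we have $M\ge ce^\tau$. The choice of $\Lambda$ gives $R_I^{1-k}E_I\le1$. So (6.1) yields
$$M\le Ce^{12\delta\tau}\big(2+(I+1)e^{-c_2\tau/3}M\big).$$
As $12\delta<c_2/3<1$, this is impossible for large $\tau$. $\square$

## 7. Regularity of free boundary

In this section we collect the preceding results.

*Proof of Theorem 1.2.* By Propositions 3.1 and 3.4, outside a set of dimension at most $n-2$, every point of $\Gamma_0$ has a half-space blow-up or has infinite order.

In the first case, $u$ is a sheet in a small ball. In the second, Theorem 6.3 shows that $u$ is the sum of two sheets with a common free boundary. By Proposition 4.1 and Lemma 4.2(a), the graph $g=\varphi(\cdot,0)$ of a sheet is real analytic. So are the boundary values of its direction $(1,q)/\langle q\rangle$. Thus the point is analytic in both cases. $\square$

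*Proof of Corollary 1.4.* Since $u\in C^1$, the boundary of $\mathrm{int}\{u=0\}$ in $D$ lies in $\Gamma_0$. An analytic point on it is one-sided, and hence regular. If the components of $u$ are nonnegative, then $\nabla u=0$ on $\{u=0\}$, so $\Gamma=\Gamma_0$. $\square$

*Proof of Theorem 1.3.* Let $w$ be the vector of all first difference quotients of $u$ with a given step. By (2.1), $w\cdot\Delta w\ge0$. In particular, $\mathfrak m=\Delta|\nabla u|$ is a nonnegative Radon measure.

For $\Gamma_0$ we follow the scalar argument in [5]. Test with $w\min(1,\varepsilon/|w|)$ times a cutoff, and let the step tend to $0$. On compact sets this gives
$$\int_{\{|\nabla u|<\varepsilon\}}|D^2u|^2\le C\varepsilon .$$
Since $|\Delta u|\ge1$ where $u\ne0$, the set $\{u\neq0,\ |\nabla u|<Cr\}$ locally has measure $O(r)$. By Proposition 2.1, it fills a fixed fraction of every ball $B_r(y)$ with $y\in\Gamma_0$. So there are only $O(r^{1-n})$ disjoint such balls, and $\Gamma_0$ has locally finite $\mathcal H^{n-1}$-measure.

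The points of $\Gamma_1$ where $\nabla u$ has rank at least $2$ lie locally in $C^1$ manifolds of codimension $2$. At any other $y\in\Gamma_1$, write $\nabla u(y)=a\,\mathbf e\otimes\nu$ with $a>0$. Since $u\in C^{1,3/4}$,
$$|\nabla u|=\mathbf e\cdot\partial_\nu u+O(|x-y|^{3/2}).$$
Also $\mathbf e\cdot\Delta u(y+rx)\to\operatorname{sign}(x\cdot\nu)$ a.e. as $r\to0$. For a radial cutoff $\chi$, it follows that
$$r^{1-n}\int\chi\Big(\frac{x-y}r\Big)\,d\mathfrak m\ \longrightarrow\ 2\int_{\nu^\perp}\chi>0 .$$
By the density theorem, $\mathcal H^{n-1}\le C\mathfrak m$ on these points. This proves local finiteness.

Under (1.3), rectifiability follows from Theorem 1.2 for $\Gamma_0$, and from the implicit function theorem for $\Gamma_1$. $\square$

## Appendix A. Estimates for the degenerate linear system

Let $a=2$ for the first component and $a=4$ for the others. The space $\mathcal Y$ consists of data with components $\operatorname{div}(t^aX)+t^{a-1}b$, where $X,b\in C^{1/2}$, with the quotient norm. Setting $t=|y|$ with $y\in\mathbb R^{a+1}$ lifts $t^{-a}\operatorname{div}(t^a\nabla\,\cdot)$ to the Laplacian of $\mathbb R^{n+a}$.

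**Lemma A.1.** *Let $\Phi(x)=e^{\zeta\psi(|x|)}x$, where $\psi$ is a real cutoff and $\zeta\in i[-\pi,\pi]$. For $\phi\in\mathcal Y$ supported in $B_1$, the equation $\mathcal L_\Phi Z=\phi$ has a unique solution in $\dot H^1(t^2)\times\dot H^1(t^4)$ on the half-space. It satisfies $\|Z\|_1\le C\|\phi\|_{\mathcal Y}$.*

*Proof.* The map $\Phi$ lifts to a radial deformation of $\mathbb R^{n+a}$. Put $s=\log|x|$, $\varsigma=s+\zeta\psi$ and $c=(n+a-2)/2$. On $\mathbb R\times S^{n+a-1}$, the bilinear form of the lifted operator is
$$\int e^{2c\varsigma}\Big(\frac{Z_sW_s}{\varsigma'}+\varsigma'\,\nabla_\theta Z\cdot\nabla_\theta W\Big).$$
For $Z=e^{-c\varsigma}z$ and $W=e^{-c\varsigma}\bar z$, it equals
$$\int\frac{|z_s|^2}{\varsigma'}+\varsigma'\big(c^2|z|^2+|\nabla_\theta z|^2\big).$$
Since $\varsigma'$ is bounded and $\operatorname{Re}\varsigma'=1$, this form is coercive. The Lax–Milgram theorem gives a unique solution, which is radial in $y$ by uniqueness.

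For regularity, write
$$t^{a-1}b=\partial_t\Big(t^a\int_0^1s^{a-1}b(x',st)\,ds\Big).$$
Subtract from $Z$ a $C^{1,1/2}$ function with zero trace and a suitable normal derivative, so that $X_n=0$ on $\{t=0\}$. The datum then lifts to the divergence of a $C^{1/2}$ field. The lifted operator is elliptic with smooth coefficients, so Schauder's estimate applies. $\square$

**Lemma A.2.** *Let $Z=(Z^0,Z')\in H^1(t^2)\times H^1(t^4)$ solve*
$$\mathcal L_0Z=\mathcal BZ+(t^2\phi^0,\,t^4\phi')\quad\text{in }B_1^+,$$
*where*
$$\mathcal BZ=\big(\operatorname{div}(t^2a_1\nabla Z^0)+t\,a_2\nabla Z^0+t\,a_3Z',\ \ \operatorname{div}(t^4a_4\nabla Z)\big)$$
*and the $a_i$ are small in $C^{1/2}$. Then $\|Z\|_{1-\delta}\le C(\|t^4Z\|_{L^1}+\|\phi\|_{L^\infty})$.*

*Proof.* Fix $p_0>2(n+4)$. By Hardy's inequalities, $\mathcal B$ is small as an operator $W_0^{1,p}\to W^{-1,p}$ on the lifted balls, for $2\le p\le p_0$. For the coupling term, one uses $\int t^2|Z'|^p\le C\int t^4|\nabla Z'|^p$. The operator $\mathcal B$ is also small from $C^{1,1/2}$ to $\mathcal Y$.

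So $\mathcal L_0-\mathcal B$ inherits the Calderón–Zygmund estimates, and those of Lemma A.1 with $\zeta=0$. Apply them to cutoffs of $Z$. By the Sobolev embedding, each step lowers $1/p$ by $1/(n+4)$, until $Z\in W^{1,p_0}_{loc}$. One more step gives $Z\in C^{1,1/2}_{loc}$, with
$$\|Z\|_r\le C(R-r)^{-C}\big(\|Z\|_{L^\infty(B_R^+)}+\|\phi\|_\infty\big).$$
Interpolate the $L^\infty$ norm between $\|Z\|_R$ and $\|t^4Z\|_{L^1}$, and absorb. $\square$

## Appendix B. Solutions with a prescribed analytic free boundary

**Lemma B.1.** *There are $L_0,\kappa_0>0$ with the following property. Let $|\mathbf e|=1$ and $\sigma\le\kappa_0$. Let $g$ and $\mathbf a\perp\mathbf e$ be holomorphic and bounded by $\kappa_0$ in the ball of radius $L_0$ in $\mathbb C^{n-1}$, and real at real points.*

*Then there is an analytic solution $U[g,\mathbf a]=\frac12s^2\mathbf b$ in $B_2$. Here $s$ is the signed distance to the graph of $g$, and $\mathbf b=(\mathbf e+\mathbf a)/|\mathbf e+\mathbf a|$ on the graph. The map $\mathbf b$ depends analytically on $(g,\mathbf a,\sigma)$, and equals $\mathbf e$ when these vanish.*

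*At zero data, the derivative of $U$ in the direction $(\dot g,\dot{\mathbf a})$ is the unique analytic solution $v=a\mathbf e+x_n^2b$, with $b\perp\mathbf e$, of $\Delta v=2x_n^{-2}v^\perp$ such that*
$$a=0,\qquad\partial_na=-\dot g,\qquad b=\dot{\mathbf a}/2\qquad\text{on }\{x_n=0\}.$$

*Proof.* Use normal coordinates $(x',s)$, and write $\Delta=\partial_s^2+\mathcal D$. The operator $\mathcal D$ has tangential derivatives of order at most two and a first-order term in $s$. Take $X=\partial_s^2U$ as the unknown. Then $\mathbf b=TX$, where $T=2s^{-2}\partial_s^{-2}$. The equation reads
$$X=f\big(\sigma s^2|TX|/2\big)\frac{TX}{|TX|}-\mathcal D\partial_s^{-2}X .$$

Work in the Banach algebra of power series in $(x',s)$ with norm
$$\sum_\gamma|X_\gamma|\,\frac{\gamma!}{|\gamma|!}\,L_1^{|\gamma'|}4^{\gamma_n}.$$
These series converge where $\sum_i|x_i|/L_1+|s|/4\le1$. The operator $\partial_i\partial_s^{-1}$ has norm at most $4/L_1$. The operator $T$ multiplies $s^j$ by $2/((j+1)(j+2))$, so it has norm $1/3$ on the ideal $(s)$.

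The right-hand side preserves the affine space $(\mathbf e+\mathbf a)/|\mathbf e+\mathbf a|+(s)$. At zero data it fixes $X=\mathbf e$, and its derivative there has norm at most $\frac13+16n/L_1^2$. Take $L_1$ large and $L_0\gg L_1$, and apply the implicit function theorem.

The last assertion follows by differentiating the equation, since the stated data determine the power series of $a$ and $b$. $\square$
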